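# Convergence of quantum cohomology and the Stokes structure of blowups and projective bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the big quantum cohomology of every smooth complex projective variety converges. We then extend Sabbah's method of spreading Stokes data out from a point where exponents coalesce. We use it to prove that the formal decompositions of Iritani for blowups, and of Iritani–Koto for projective bundles, are analytic in the parameters, and that their sectorial lifts are given by Orlov's functors. Consequently Gamma conjecture II is preserved by blowups and projective bundles.

## 1. Introduction

Sabbah [Sa], following Cotti–Dubrovin–Guzzetti [CDG], showed that Stokes data at a point where exponents coalesce extend uniquely to a neighbourhood of that point. We apply this idea to the quantum connection of a blowup or a projective bundle.

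Here the formal model is a sum of quantum connections, which need not be semisimple. The degenerate point is where the Novikov variables of the base vanish, and there the Stokes data can be computed. Spreading them out requires convergence of quantum cohomology, which we prove first by a separate positivity argument.

### Results

**Theorem A.** *Let $X$ be a smooth complex projective variety, $H$ a very ample class, and $\|\cdot\|$ a norm on $H^*(X;\mathbb C)$. There is a constant $C$ such that, for all $d\ge1$, $n\ge0$ and $\alpha_i\in H^*(X;\mathbb C)$,*
$$\sum_{H\cdot\beta=d}\big|\langle\alpha_1,\dots,\alpha_n\rangle_{0,n,\beta}\big|\le C^{n+d}d^n\prod_i\|\alpha_i\|\le n!\,(eC)^{n+d}\prod_i\|\alpha_i\|.$$
*In particular, the genus-zero potential and the big quantum product of $X$ converge near the large radius limit.*

**Theorem B** (stated precisely as Theorem 3.2). *For every blowup of a smooth projective variety along a smooth centre, and every projective bundle over a smooth projective variety, the formal decomposition of the even quantum $D$-module is analytic in the parameters. Under the $\widehat\Gamma$-integral structure, its sectorial lifts are induced by mutations of Orlov's semiorthogonal decomposition.*

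**Theorem C.** *If $Z$ satisfies Gamma conjecture II, so does $\mathbb P(V)$ for every vector bundle $V$ on $Z$. If $X$ and a smooth subvariety $Z\subset X$ satisfy it, so does $\mathrm{Bl}_ZX$. In particular it holds for all smooth projective rational surfaces, all $\overline M_{0,n}$, all Bott–Samelson varieties, and the complete flag varieties of types $A$ and $C$.*

### Previous results

*Convergence* was conjectured by Kontsevich–Manin [KM, §4.3]; see also [Zi, Conjecture 1]. It was known for:

- toric varieties, and ambient classes on projective complete intersections [I1, Zi];
- split toric bundles over a convergent base [Kt];
- flag varieties [Fl] and GKM manifolds [Mi, I7].

Cotti [Co] proved convergence of formal Frobenius manifolds that are semisimple at the origin. For general $X$ the best bound was McLean's [Mc]. It has the form $C_1\,n!\,(C_2(d+1))!$ and does not give convergence.

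*Theorem B* was conjectured in [I5, Remark 1.5] and [IK, Remark 1.11]; see also [I4, Problem 3.4]. Iritani [I3] proved such a statement for toric blowups of weak Fano toric orbifolds. Milanov–Xia [MX] identified the exceptional objects for blowups of points. Shen–Shoemaker [SS] matched Orlov's components with asymptotic subspaces for the extremal quantum product, which is our degenerate point. Section 5 refines their calculation by identifying the maps as well as their images.

*Gamma conjecture II* [GGI] refines Dubrovin's conjecture. It was known for Grassmannians [GGI], toric Fano manifolds [FZ], quadrics [HK], del Pezzo surfaces [HKLS1], Milnor hypersurfaces [HKLS2], and individual examples such as [Qu].

## 2. Proof of Theorem A

The notation of this section is local to it. Embed $X\subsetneq\mathbb P^N$ with hyperplane class $H$. Let $M=\overline M_{0,n}(\mathbb P^N,d)$, with universal curve $\pi$, universal map $f$ and relative dualizing sheaf $\omega_\pi$. It contains the closed substack
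$$M_X=\coprod_{H\cdot\beta=d}M_\beta,\qquad M_\beta=\overline M_{0,n}(X,\beta).$$
For $a\ge1$ put
$$G_a=\pi_*(\omega_\pi\otimes f^*\mathcal O(a))=(R^1\pi_*f^*\mathcal O(-a))^\vee,$$
a vector bundle of rank $ad-1$. For any bundle $E$ put $h(E)=c(E^\vee)^{-1}$.

As in [Mc], we compare $X$ with $\mathbb P^N$. The new point is to dominate the virtual class by characteristic classes of the $G_a$.

### 2.1. Positivity

Cycles have rational coefficients. An operator on Chow groups is *positive* if it preserves effective classes. For classes or operators, $P\le P'$ means that $P'-P$ is effective or positive.

Call a bundle $E$ on a proper Deligne–Mumford stack *weakly generated* if the following holds. For every integral projective variety $T$ mapping to the stack, there is a generically finite surjection $T'\to T$ of integral projective varieties such that $E|_{T'}$ is generically generated by global sections. This property passes to pullbacks, quotients and direct sums.

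The next lemma is a variant of [Fu, Theorem 12.1].

**Lemma 2.1.** *If $E$ is weakly generated, then all $c_i(E)$ and $h_i(E)$ are positive.*

*Proof.* We claim that $0^![W]$ is effective for every $T$ as above and every integral closed subvariety $W\subset E|_T$. We use induction on $\dim T$.

We may assume that $W$ dominates $T$. Replacing $T$ by $T'$, and $W$ by a component of its preimage that dominates it, we may assume that $E|_T$ is generically generated. If $W=E|_T$, the class is $[T]$. Otherwise there is a section $\sigma$ with $\sigma^{-1}(W)\ne T$. By [Fu, §6.1 and Corollary 6.5],
$$0^![W]=\sigma^![W]=0^![W'],$$
where $W'\subset E|_{\sigma^{-1}(W)}$ is the normal cone of $\sigma^{-1}(W)$ in $W$. Its components lie over proper subvarieties of $T$, so induction proves the claim.

Every integral closed substack has a generically finite cover by a projective variety. Taking $W$ to be the zero section therefore shows that $c_{\rm top}(E)$ is positive.

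Let $e=\operatorname{rk}E$. Then $c_i(E)$ is obtained by applying $c_{\rm top}(E\boxtimes\mathcal O(1))$ on the product with $\mathbb P^{e-i}$ and pushing forward. Likewise $h_i(E)$ is obtained from $c_1(\mathcal O(1))^{e-1+i}$ on the bundle of rank-one quotients of $E$. Both $E\boxtimes\mathcal O(1)$ and this $\mathcal O(1)$ are quotients of sums of copies of $E$, hence weakly generated. ∎

**Lemma 2.2.** *The bundle $G_a$ is weakly generated.*

*Proof.* Let $T\to M$ be given. Choose a form $u$ of degree $a$ such that, over a dense open subset of $T$, the section $f^*u$ has $ad$ simple zeros away from the special points.

Orderings of these zeros form a finite étale cover of this open set inside $T\times_M\overline M_{0,n+ad}(\mathbb P^N,d)$. Let $T'$ be the closure of one component. The universal curve $\pi'$ over $T'$ has disjoint sections $p_1,\dots,p_{ad}$ in its smooth locus, and $f^*u$ vanishes along them. Multiplication by $f^*u$ gives a map
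$$\pi'_*\omega_{\pi'}\Big(\sum p_i\Big)\longrightarrow\pi'_*(\omega_{\pi'}\otimes f^*\mathcal O(a)),$$
which is generically an isomorphism.

The source is trivial: in genus zero, residues identify it with $\mathcal O^{ad-1}$. The target is $G_a|_{T'}$, because $R^1\pi_*f^*\mathcal O(-a)$ is compatible with forgetting marked points. ∎

### 2.2. Dominating the virtual class

**Proposition 2.3.** *There are positive integers $a_1,\dots,a_m$, depending only on $X\subset\mathbb P^N$, with the following property. Put $G=\bigoplus G_{a_i}$. Then $[M_\beta]^{\rm vir}=Z_\beta^+-Z_\beta^-$ for effective classes $Z^\pm_\beta$ on $M_\beta$ such that, on $M$,*
$$\sum_\beta(Z_\beta^++Z_\beta^-)\le c(G)h(G)\cap[M].$$

*Proof.* **Step 1: equations with values in a weakly generated bundle.** Suppose forms $u_1,\dots,u_e$ of degree $k$ generate the ideal sheaf of $X$. Then $M_X$ is the zero scheme of the section $(f^*u_i)$ of $(\pi_*f^*\mathcal O(k))^{\oplus e}$.

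The forms $x_i\,dx_j-x_j\,dx_i$ give sections of $\omega_\pi\otimes f^*\mathcal O(2)$. Multiplying by them defines a map
$$\pi_*f^*\mathcal O(k)\longrightarrow G_{k+2}^{\oplus\binom{N+1}2}.$$
It is injective on every fibre. Indeed, an element of the kernel vanishes on all noncontracted components, and then on the contracted ones by connectedness.

Hence $M_X$ is the zero scheme of a section $\sigma$ of a bundle $E$ which is a sum of a fixed number of copies of $G_{k+2}$.

**Step 2: the Segre class.** Let $\mathcal C\subset E|_{M_X}$ be the normal cone of $M_X$ in $M$. Let $\mathcal Q$ be the universal quotient on the bundle of lines $\mathrm{pr}:\mathbb P(E\oplus\mathcal O)\to M$. It is weakly generated, so
$$\zeta_\beta:=c(E)\cap s(M_\beta,M)=\mathrm{pr}_*\big(c(\mathcal Q)\cap[\mathbb P(\mathcal C|_{M_\beta}\oplus\mathcal O)]\big)$$
is effective.

The graphs of $t\sigma$ give a rational equivalence between the zero section and $[\mathbb P(\mathcal C\oplus\mathcal O)]+[\mathrm{Bl}_{M_X}M]$; see [Fu, Remark 5.1.1]. On the zero section, $\mathcal Q=E$. Therefore
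$$\sum_\beta\zeta_\beta\le c(E)\cap[M].\tag{2.1}$$

**Step 3: the obstruction bundle.** The normal bundle $\mathcal N$ of $X$ is globally generated. So $R^1\pi_*f^*\mathcal N=0$, and $F=\pi_*f^*\mathcal N$ is a bundle on $M_X$. By functoriality of virtual pullback [Ma], $\mathcal C$ embeds in $F$, and the virtual class is its intersection with the zero section. Thus $[M_\beta]^{\rm vir}$ is the component of the expected dimension of
$$c(F)\cap s(M_\beta,M)=c(F)c(E)^{-1}\cap\zeta_\beta.\tag{2.2}$$

For an ample bundle $V$ on $X$, the bundle $f^*V^\vee$ has no sections on any fibre of $\pi$. Hence $G(V)=(R^1\pi_*f^*V^\vee)^\vee$ is a bundle, and $G(-)$ preserves short exact sequences of ample bundles.

For any bundle $V$, choose a surjection $\mathcal O(-a)^{\oplus t}\to V$. For $l\gg0$ its kernel becomes ample after twisting by $\mathcal O(l)$. So $G(V(l))$ is a quotient of $G_{l-a}^{\oplus t}$, and is weakly generated.

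Now fix an exact sequence of bundles $0\to\mathcal N^\vee\to\mathcal O(b)^{\oplus t}\to V'\to0$, and a large $l$ depending only on $X$. For $1\le j\le N+1$ we obtain exact sequences of weakly generated bundles
$$0\to W_j\to G_{b+jl}^{\oplus t}\to G(V'(jl))\to0,\qquad W_j=G(\mathcal N^\vee(jl)).$$
Lemma 2.1 and the Whitney formula give $c(W_j)\le c(G_{b+jl})^t$ and $h(W_j)\le h(G_{b+jl})^t$.

Tensor the Koszul complex of $x_0^l,\dots,x_N^l$ with $\mathcal N$ and apply $R\pi_*f^*$. This gives
$$[F]=\sum_{j=1}^{N+1}(-1)^j\binom{N+1}j[W_j^\vee].$$
Up to a sign in each degree, $c(W_j^\vee)$, $c(W_j^\vee)^{-1}$ and $c(E)^{-1}$ equal $c(W_j)$, $h(W_j)$ and $h(E)$ respectively. Hence $c(F)c(E)^{-1}=P_+-P_-$, where $P_\pm$ are positive and
$$P_++P_-\le h(E)c(G')h(G'),\qquad G'=\bigoplus_jG_{b+jl}^{\oplus t\binom{N+1}j}.$$

Let $Z_\beta^\pm$ be the component of the expected dimension of $P_\pm\cap\zeta_\beta$, and let $G=E\oplus G'$. The result follows from (2.1) and (2.2). ∎

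### 2.3. An estimate on projective space

The next estimate uses graph sums, in the spirit of [Zi, I7]. Write $H_i=\mathrm{ev}_i^*H$.

**Lemma 2.4.** *For fixed $a_1,\dots,a_m$, we have $\big|\int_Mc(G)h(G)e^{H_1+\dots+H_n}\big|\le C^d(2d)^n$.*

*Proof.* Forgetting the marked points one at a time, the integral becomes
$$\int_{\overline M_{0,0}(\mathbb P^N,d)}c(G)h(G)\kappa^n,\qquad\kappa=\pi_*f^*e^H.$$
This is the constant term of the torus-equivariant integral, which is a power series in the weights $\lambda_0,\dots,\lambda_N$.

The fixed loci are indexed by trees $\Gamma$. Vertices carry labels $i_v\in\{0,\dots,N\}$, with adjacent labels distinct. Edges carry degrees $d_e\ge1$ with sum $d$. For an edge $e$ from $v$ to $v'$, put $w_{v,e}=d_e/(\lambda_{i_v}-\lambda_{i_{v'}})$.

By Kontsevich's formula [Ko], the integral of the inverse normal Euler class over a fixed locus is $(|\mathrm{Aut}\,\Gamma|\prod d_e)^{-1}$ times the following factors. An edge with end labels $i,j$ contributes
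$$\frac{(-1)^{d_e}d_e^{2d_e}}{(d_e!)^2(\lambda_i-\lambda_j)^{2d_e}}\prod_{l\ne i,j}\prod_{b=0}^{d_e}\Big(\frac{b\lambda_i+(d_e-b)\lambda_j}{d_e}-\lambda_l\Big)^{-1}.$$
A vertex $v$ of valence $k_v$ contributes
$$\prod_{l\ne i_v}(\lambda_{i_v}-\lambda_l)^{k_v-1}\Big(\sum_{e\ni v}w_{v,e}\Big)^{k_v-3}\prod_{e\ni v}w_{v,e}.$$

By the normalization sequence, the Chern roots of $G_a$ on a fixed locus are pure weights. They are $(b\lambda_i+(ad_e-b)\lambda_j)/d_e$ for $0<b<ad_e$, and $a\lambda_{i_v}$ with multiplicity $k_v-1$. The class $\kappa$ restricts to $\sum_ed_e(e^{\lambda_i}-e^{\lambda_j})/(\lambda_i-\lambda_j)$.

Substitute $\lambda_j=\zeta e^{2\pi\mathrm ij/(N+1)}$, and put $\epsilon=1/(2\max a_i)$. For $|\zeta|\le\epsilon$, all Chern roots have modulus at most $1/2$. So $|c(G)h(G)|\le3^{\operatorname{rk}G}$ and $|\kappa|\le2d$.

Now let $|\zeta|=\epsilon$. Each chord $[\lambda_i,\lambda_j]$ stays a fixed distance from the other $\lambda_l$. So an edge factor is at most $C^{d_e}$.

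Put $d_v=\sum_{e\ni v}d_e$. Since $\operatorname{Re}(1-w)^{-1}=1/2$ for $|w|=1$, $w\neq1$, we have
$$d_v/(2\epsilon)\le\Big|\sum_{e\ni v}w_{v,e}\Big|\le Cd_v.$$
Using $d_v^{k_v-1}\le(k_v-1)!\,e^{d_v}$, a vertex factor is at most $C^{d_v}(k_v-1)!$.

The graph sum is therefore at most
$$C^d(2d)^n\sum_\Gamma\frac{\prod_v(k_v-1)!}{|\mathrm{Aut}\,\Gamma|}.$$
The last sum is at most the number of decorated plane trees, which is at most $\sum_{k\le d}4^k(N+1)^{k+1}\binom{d-1}{k-1}\le C^d$.

Each graph term is holomorphic for $0<|\zeta|\le\epsilon$. Cauchy's formula now bounds the constant term. ∎

*Proof of Theorem A.* Give $X$ a Kähler metric of class $H$. Represent each $\alpha_i$ by a closed form of pointwise norm at most $C\|\alpha_i\|$. On $X^n$, the norm of the exterior product of these forms is the product of their norms.

By Wirtinger's theorem, an effective cycle $W$ on $X^n$ has volume $\int_We^{H_1+\dots+H_n}$. Hence
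$$\Big|\int_W\alpha_1\times\dots\times\alpha_n\Big|\le C^n\prod_i\|\alpha_i\|\int_We^{H_1+\dots+H_n}.$$
Apply this to $W=\mathrm{ev}_*Z_\beta^\pm$ and sum over $\beta$. The operator $e^{\sum H_i}$ is positive, so Proposition 2.3 and Lemma 2.4 give the first inequality. The second follows from $d^n\le n!\,e^d$. ∎

## 3. Precise statement of Theorem B

### 3.1. The quantum connection

From now on $H(Y)$ denotes even cohomology with complex coefficients, with Poincaré pairing $(\ ,\ )$. The quantum connection is
$$\nabla_\alpha=\partial_\alpha+z^{-1}\alpha\star_\tau,\qquad\nabla_{z\partial_z}=z\partial_z-z^{-1}E\star_\tau+\mu,\qquad\nabla_{\xi Q\partial_Q}=\xi Q\partial_Q+z^{-1}\xi\star_\tau.$$
Here $E$ is the Euler field, $\mu=(\deg-\dim Y)/2$, and $\xi\in H^2(Y)$.

Let $L_Y(Q,\tau,z)=1+O(z^{-1})$ be the standard fundamental solution [I2]. The columns of $L_YQ^{-(\cdot)/z}z^{-\mu}z^{c_1(Y)}$ are flat, where $Q^{-(\cdot)/z}=e^{-b/z}$ if $Q^d=e^{b\cdot d}$. Moreover
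$$L_Y|_{Q=0}=e^{-\tau/z},\qquad L_Y1=1-\tau/z+O(z^{-2}).$$

Let $\Omega_Y\subset H(Y)$ be the interior of the set where the quantum product at $Q=1$ converges absolutely. We regard the product as a series in the $e^{\tau_2\cdot d}$, where $\tau_2$ is the $H^2$-part of $\tau$, and in the remaining coordinates. The set $\Omega_Y$ is nonempty by Theorem A and connected by logarithmic convexity. For $z\neq0$, the function $L_Y$ is holomorphic wherever the product converges, since it solves linear equations with regular singularities in $Q$.

The $\widehat\Gamma$-integral structure [I2] sends a topological $K$-class $F$ to the flat section
$$\mathfrak s_Y(F)=(2\pi)^{-\dim Y/2}L_Y|_{Q=1}\,z^{-\mu}z^{c_1(Y)}\,\widehat\Gamma_Y\operatorname{Ch}F,\qquad\operatorname{Ch}=(2\pi\mathrm i)^{\deg/2}\operatorname{ch}.$$
Here $\widehat\Gamma_Y$ is the product of $\Gamma(1+\delta)$ over the Chern roots $\delta$ of $T_Y$. One has
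$$\chi(F,F')=\big(\mathfrak s_Y(F)(e^{-\pi\mathrm i}z),\ \mathfrak s_Y(F')(z)\big).\tag{3.1}$$

### 3.2. The two geometries

Let $Z$ be connected, smooth and projective. Let $V$ be a bundle on $Z$ of rank $r\ge2$, with $\rho=c_1(V)$. Let $\pi:D=\mathbb P(V)\to Z$ be the bundle of lines. We treat two cases together.

- **Projective bundle** ($\varepsilon=0$). Here $Y=D$, $j=\mathrm{id}$, $X=Z$, $\varphi=\pi$ and $p=c_1(\mathcal O(1))$. After twisting $V$, we assume that $V^\vee$ is globally generated.
- **Blowup** ($\varepsilon=1$). Here $\varphi:Y=\mathrm{Bl}_ZX\to X$, $V=N_{Z/X}$, $j:D\hookrightarrow Y$ and $p=-[D]$.

Put $\nu=r-\varepsilon$. Then $c_1(Y)-\nu p$ is pulled back from $X$, and $j^*c_1(Y)=\nu p+c_1(Z)+\rho$. For $k\in\mathbb Z$ set
$$\theta_k=-\frac{2\pi}\nu\Big(k+\frac\varepsilon2\Big),\qquad u_k=\nu e^{\mathrm i\theta_k},\qquad Y_k=Z,\qquad\Phi_kF=j_*(\pi^*F\otimes\mathcal O(k)).$$

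The index set $I$ consists of the $\nu$ integers $k$ with $-\pi<\theta_k\le\pi$. For a blowup it has one more element $*$, with
$$\theta_*=0,\qquad u_*=0,\qquad Y_*=X,\qquad\Phi_*=L\varphi^*.$$
Ordered by decreasing $\theta_a$, the categories $\Phi_aD^b(Y_a)$, $a\in I$, form Orlov's semiorthogonal decomposition of $D^b(Y)$; see [Or] and [SS, §1.1].

Choose ample integral classes $\omega_1,\dots,\omega_b$ forming a basis of $\mathrm{NS}(X)_{\mathbb Q}$, and use the same symbols for their pullbacks. On $Y$, $X$ and $Z$, substitute $Q^d=\prod_lx_l^{\omega_l\cdot d}$. Thus the Novikov variable $q$ of a line in a fibre of $\pi$ is set to $1$. Write $s=(x,\tau)$ with $\tau\in H(Y)$.

By Theorem A, the products of $X$ and $Z$ converge for parameters in any given bounded set once $x$ is small. On $Y$, the dimension axiom shows that a nonzero $n$-point invariant of degree $d$ satisfies $p\cdot d\le C(1+n+\omega_1\cdot d)$. Since $p+m\omega_1$ is ample for $m\gg0$, Theorem A shows that the product of $Y$ converges near $s=0$.

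We use the following result, with $q=1$. The dependence on $q$ is recovered by homogeneity.

**Theorem 3.1** ([I5, Theorem 5.18], restated in [I6, §2]; [IK, Theorem 1.7 and §5]). *There are series $\sigma_a(s)\in H(Y_a)[[s]]$ and an invertible map $\Psi=(\Psi_a):H(Y)\to\bigoplus_{a\in I}H(Y_a)$ over $\mathbb C[[s,z]]$ with the following properties. Write $\Psi^\circ=\Psi|_{s=0}$.*

1. *$\Psi$ intertwines the quantum connection of $Y$ with the sum of the connections pulled back by the $\sigma_a$. It satisfies $\sum_a(\Psi_a(-z)\alpha,\Psi_a(z)\alpha')=(\alpha,\alpha')$. The Jacobian $\partial(\sigma_a)/\partial\tau$ is invertible at $s=0$.*
2. *$\sigma_*(0)\in H^{\ge4}(X)$, and $\sigma_k(0)\in u_k-\mathrm i\theta_k\rho+H^{\ge4}(Z)$.*
3. *For homogeneous $\alpha\in H(X)$ and $\beta\in H(Z)$,*
$$\Psi^\circ_*\varphi^*\alpha=\alpha+\cdots,\qquad\Psi_k^\circ j_*\pi^*\beta=(-\mathrm i)^\varepsilon\nu^{-1/2}e^{\mathrm i\theta_k(1-\nu)/2}(\beta+\cdots).$$
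*The dots denote terms of higher total degree, where $\deg z=2$.*

Our $k$ is congruent modulo $\nu$ to the index $j$ of [I5], and to $-j$ in [IK]. We have changed the $\Psi_k$ by signs and the $\sigma_k$ by integer multiples of $2\pi\mathrm i\rho$. Neither change affects (1).

Call $\theta\in\mathbb R$ *admissible* if $e^{\mathrm i\theta}$ is parallel to no $u_a-u_b$ with $a\ne b$. Write $a<_\theta b$ if $\operatorname{Im}(e^{-\mathrm i\theta}u_a)>\operatorname{Im}(e^{-\mathrm i\theta}u_b)$. Let $\Sigma_\theta$ denote a sector $|\arg z-\theta|<\pi/2+\eta$ with $\eta>0$ small.

**Theorem 3.2.** *Let $\theta$ be admissible.*

1. *The $\sigma_a$ and all $z$-coefficients of $\Psi$ converge on a common neighbourhood $U$ of $s=0$. There is a holomorphic isomorphism of connections $\Psi^\theta$ on $U\times\Sigma_\theta$ with asymptotic expansion $\Psi$ as $z\to0$, uniformly in $s$.*
2. *There are linear maps $R_a^\theta:K^0_{\rm top}(Y_a)_{\mathbb C}\to K^0_{\rm top}(Y)_{\mathbb C}$, independent of $s$, such that*
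$$\Psi^\theta\,\mathfrak s_Y(R_a^\theta F)\Big(\tau+\sum_l\omega_l\log x_l\Big)=\mathfrak s_{Y_a}(F)\Big(\sigma_a(s)+\sum_l\omega_l\log x_l\Big)$$
*whenever all $x_l\ne0$.*
3. *$R_k^\theta=\Phi_k$ if $|\theta-\theta_k|\le\pi/2$, and $R_*^\theta=\Phi_*$ if $|\theta|<\pi/\nu$.*
4. *The $R_a^\theta$ are induced by fully faithful Fourier–Mukai functors. Their images, in the order $<_\theta$, form a semiorthogonal decomposition of $D^b(Y)$ obtained from Orlov's by mutations.*

## 4. Spreading out the Stokes data

Let $\mathcal D=\sum s_i\partial_{s_i}$.

**Lemma 4.1.** *Let $\omega$ be a nilpotent matrix, and $\Xi(s)$ a matrix power series with $\Xi(0)=0$. The equation*
$$\mathcal DB+z^{-1}[\omega,B]+z^{-1}\Xi B=0,\qquad B|_{s=0}=1,\tag{4.1}$$
*has a unique formal solution, and $B-1$ has entries in $z^{-1}\mathbb C[z^{-1}][[s]]$. Suppose that $\Xi$ converges. Then for every $\delta>0$ there is a neighbourhood $U$ of $0$ such that $B^{\pm1}$ converge on $U\times\mathbb C^*$ and $\|B^{\pm1}\|\le2e^{\delta/|z|}$.*

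*Proof.* The parts of degree $k$ in $s$ satisfy
$$B_k=-z^{-1}(k+z^{-1}\operatorname{ad}\omega)^{-1}\sum_{l=1}^k\Xi_lB_{k-l}.$$
This proves the first assertion.

If $(\operatorname{ad}\omega)^m=0$, the operator in front of the sum has norm at most $C_\delta\max(1,\delta/(mk|z|))^m$. Also $\|\Xi_l\|\le(C|s|)^l$, and $\prod_{k\ge1}\max(1,y/k)\le e^y$ for $y\ge0$. Expanding the recursion over the $2^{k-1}$ compositions of $k$ gives
$$\|B_k\|\le(C'_\delta|s|)^ke^{\delta/|z|}.$$
The same argument applies to the equation for $B^{-1}$. ∎

The next proposition replaces Sabbah's extension theorem in our setting. Its proof is a $\bar\partial$ argument of Malgrange–Sibuya type. Related convergence arguments use Gevrey Birkhoff factorization [I1, Kt] or Riemann–Hilbert problems [Co].

**Proposition 4.2.** *Let $A,B$ be matrices over $\mathbb C[z^{-1}][[s]]$ equal to $1$ at $s=0$ and at $z=\infty$. Let $\Psi$ be invertible over $\mathbb C[[s,z]]$, put $\Psi^\circ=\Psi|_{s=0}$, and suppose that*
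$$\Psi B=A\Psi^\circ.\tag{4.2}$$
*Assume that:*

- *$B$ satisfies the convergence conclusion of Lemma 4.1;*
- *$\Psi^\circ$ is the asymptotic expansion of holomorphic matrices $\Psi^\circ_+$ on $\Sigma_\theta$ and $\Psi^\circ_-$ on $\Sigma_{\theta+\pi}$, whose difference on the overlaps is $O(e^{-c/|z|})$ for some $c>0$.*

*Then there is a neighbourhood $U$ of $0$ such that $A$ converges on $U\times\mathbb C^*$ and the $z$-coefficients of $\Psi$ converge on $U$. Moreover $A\Psi^\circ_+B^{-1}$ has asymptotic expansion $\Psi$ on $\Sigma_\theta$, uniformly on $U$.*

*Proof.* Glue $\Psi_\pm^\circ$ with a partition of unity in $\arg z$. This gives a smooth matrix $g$ on a small punctured disc $0<|z|\le r_0$. It has expansion $\Psi^\circ$ in every direction, $g^{\pm1}$ are bounded, and $b:=g^{-1}\bar\partial g=O(|z|^{-1}e^{-c/|z|})$.

Let $\psi$ be a cutoff function supported in $|z|<r_0$ and equal to $1$ near $0$. On $\mathbb C^*$ put
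$$N=1+\psi\,(gB^{-1}g^{-1}-1),\qquad w=N^{-1}\bar\partial N.$$
The matrix $N$ is invertible for small $s$. Near $z=0$ we have
$$w=g\,(BbB^{-1}-b)\,g^{-1}.$$
Taking $\delta=c/4$ gives $w=O(e^{-c/(3|z|)})$, uniformly in $s$. Also $w$ is supported in $|z|\le r_0$, holomorphic in $s$, and zero at $s=0$. By the Schwarz lemma, $\|w\|_\infty=O(|s|)$.

Let $\mathcal Tu(z)=\frac1\pi\int u(\zeta)(z-\zeta)^{-1}d^2\zeta$ be the Cauchy transform. It is bounded in the sup norm on functions supported in the disc. So for small $s$ the equation
$$S=1+\mathcal T(Sw)\tag{4.3}$$
has a bounded solution, given by a Neumann series and holomorphic in $s$. Since $w|_{s=0}=0$, the equation determines the Taylor coefficients of $S$ recursively.

We claim that the formal series $AN$ also solves (4.3). Near $z=0$ it equals $(AgB^{-1})g^{-1}$. By (4.2), each $s$-coefficient of $AgB^{-1}$ is asymptotic to the corresponding coefficient of $\Psi$, so it is bounded. Furthermore $\bar\partial(AN)=ANw$, and $AN\to1$ at infinity. Thus $AN-\mathcal T(ANw)$ is, coefficient by coefficient, bounded and holomorphic on $\mathbb C^*$ with limit $1$. Liouville's theorem proves the claim.

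Hence $AN$ is the Taylor series of $S$, and $A=SN^{-1}$ converges on $U\times\mathbb C^*$.

Since $Sw$ is uniformly exponentially small at $0$, the identity
$$\frac1{z-\zeta}=-\sum_{m<n}\frac{z^m}{\zeta^{m+1}}+\frac{z^n}{\zeta^n(z-\zeta)}$$
shows that $S$ has a uniform asymptotic expansion in powers of $z$, with coefficients holomorphic on $U$. For small $z\in\Sigma_\theta$,
$$A\Psi_+^\circ B^{-1}=Sg\,\big(1+B(g^{-1}\Psi^\circ_+-1)B^{-1}\big)=Sg\,\big(1+O(e^{-c/(2|z|)})\big).$$
So the left side has such an expansion too. Comparing Taylor coefficients in $s$ and using (4.2), this expansion is $\Psi$. ∎

*Proof of Theorem 3.2(1) and (2).* Write $L(s)=L_Y(x,\tau,z)$ and $L'(s)=\bigoplus_aL_{Y_a}(x,\sigma_a(s),z)$. Put
$$B=L(s)L(0)^{-1},\qquad A=L'(s)L'(0)^{-1}.$$

At $s=0$, quantum multiplication by $\omega_l$ is the cup product. It commutes with $L(0)$, $L'(0)$ and $\Psi^\circ$, by the equations in the direction $x_l\partial_{x_l}$. So $A$ and $B$ solve equations of the form (4.1), with $\omega=\sum\omega_l$. The equation for $B$ has convergent coefficients.

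Both $\Psi B$ and $A\Psi^\circ$ solve the same recursion over $\mathbb C((z))$, with initial value $\Psi^\circ$. This gives (4.2), which is the factorization used in [I5, §5.8] and [HYZZ].

At $s=0$, the flat sections of the $a$-th summand are
$$y_a=(2\pi)^{-\dim Y_a/2}e^{-\sigma_a(0)/z}z^{-\mu}z^{c_1(Y_a)}\gamma_a,\qquad\gamma_a\in H(Y_a).\tag{4.4}$$
Thus this summand is a regular singular connection twisted by $e^{-u_a/z}$.

We now use the sectorial decomposition theorem [HS, §8]. It says that, for admissible $\theta$, a formal isomorphism with such a direct sum has a unique flat holomorphic lift on $\Sigma_\theta$ with that asymptotic expansion. This gives $\Psi^\circ_\pm$.

On each overlap, $\Psi^\circ_+(\Psi^\circ_-)^{-1}-1$ is flat and asymptotic to zero. Its block from $a$ to $b$ is $e^{(u_a-u_b)/z}$ times a finite sum of terms $z^m\log^lz$. It is therefore zero or exponentially small. So Proposition 4.2 applies.

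On the $a$-th summand, $A1=1-(\sigma_a(s)-\sigma_a(0))/z+O(z^{-2})$. Hence $\sigma_a$ converges. Put $\Psi^\theta=A\Psi^\circ_+B^{-1}$.

There is a constant matrix $C^\theta$ with $\Psi_+^\circ L(0)z^{-\mu}z^{c_1}=L'(0)z^{-\mu}z^{c_1}C^\theta$. At $s=0$ the operator $\omega_l/z$ is a flat endomorphism on both sides. By uniqueness of the lift, it commutes with $\Psi^\circ_+$. Consequently, with $x^{-\omega/z}=\prod_lx_l^{-\omega_l/z}$,
$$\Psi^\theta L(s)\,x^{-\omega/z}z^{-\mu}z^{c_1}=L'(s)\,x^{-\omega/z}z^{-\mu}z^{c_1}\,C^\theta.$$
This shows that $\Psi^\theta$ is flat. By the divisor equation it also gives (2), with $R^\theta_a$ determined by $C^\theta$. ∎

## 5. The Stokes data at the degenerate point

We prove Theorem 3.2(3). By Section 4 it suffices to work at $s=0$, with the sections
$$\mathfrak s^\circ(F)=(2\pi)^{-\dim Y/2}L(0)z^{-\mu}z^{c_1(Y)}\widehat\Gamma_Y\operatorname{Ch}F.$$

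### 5.1. The fundamental solution

Restore $q$ temporarily. At $s=0$ only multiples $m\ell$ of the fibre line $\ell$ contribute. Their two-point evaluation maps factor through $D\times_ZD$, which has dimension $\dim Y-1+\nu$. The virtual dimension is $\dim Y-1+m\nu$, so the two-point invariants vanish for $m\ge2$. For $m=1$ the moduli space is unobstructed and maps birationally onto $D\times_ZD$. Hence
$$p\star\alpha=p\alpha+q\,j_*\pi^*\pi_*j^*\alpha.$$

Let $J(q)$ be the Poincaré adjoint of the fundamental solution at $s=0$, $z=1$. It is the unique power series satisfying
$$J(0)=1,\qquad(p-q\partial_q)J\alpha=J(p\star\alpha).$$
By homogeneity, with $q=z^{-\nu}$,
$$(\alpha,z^\mu\mathfrak s^\circ(F))=(2\pi)^{-\dim Y/2}\big(J(q)\alpha,\ z^{c_1(Y)}\widehat\Gamma_Y\operatorname{Ch}F\big).\tag{5.1}$$

Let $\delta_i$ be the Chern roots of $V$, and put $P(t)=\prod(t+\delta_i)$. Functions of $t$ are always expanded in the nilpotent $\delta_i$. With this convention,
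$$\pi_*h(p)=\operatorname{Res}_{t=0}h(t)/P(t).$$
Let $f_\alpha\in H(Z)[t]$ be the polynomial of degree less than $r$ with $f_\alpha(p)=j^*\alpha$. Then
$$J\alpha=\alpha+\sum_{m\ge1}q^mj_*\big(f_\alpha(p-m)a_m(p)\big),\qquad a_m(t)=\frac{\prod_{l=1}^{m-1}(l-t)^\varepsilon}{\prod_{l=1}^mP(t-l)}.\tag{5.2}$$

To check this, let $\beta=\pi_*j^*\alpha$, the coefficient of $t^{r-1}$ in $f_\alpha$. Then $f_{p\alpha}=tf_\alpha-\beta P$ and $f_{j_*\pi^*\beta}=(-t)^\varepsilon\beta$. The differential equation reduces to the identities $P(t-1)a_1=1$ and $P(t-m)a_m=(m-1-t)^\varepsilon a_{m-1}$ for $m\ge2$.

### 5.2. Reading off a block

For a flat section $y$, write $\Psi^\circ_+y=\sum y_a$ as in (4.4). If $y_a\ne0$, then $\|e^{u_a/z}y_a\|$ is bounded above and below by powers of $|z|$.

Suppose only one $y_a$ is nonzero. By compatibility with the pairing, $(\alpha,z^\mu y)$ has the asymptotic expansion $(z^\mu\Psi_a^\circ(-z)z^{-\mu}\alpha,\ z^\mu y_a)$. Parts (2) and (3) of Theorem 3.1 then give the following.

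If $a=*$, then for $\alpha\in H(X)$,
$$(\varphi^*\alpha,z^\mu y)=(2\pi)^{-\dim X/2}(\alpha,z^{c_1(X)}\gamma_*)+o(1).\tag{5.3}$$
If $a=k$, put $\xi=e^{\mathrm i\theta_k}/z$. Since $\dim Y-\dim Z=\nu-1+2\varepsilon$, for $\beta\in H(Z)$ we get
$$(j_*\pi^*\beta,z^\mu y)=\frac{(-\mathrm i)^\varepsilon\,\xi^{(1-\nu)/2}e^{-\nu\xi}}{\sqrt\nu\,(2\pi)^{\dim Z/2}}\Big[(\beta,e^{\mathrm i\theta_k\rho}z^{c_1(Z)}\gamma_k)+o(1)\Big].\tag{5.4}$$

A polynomial in $\log z$ that tends to zero along a ray is zero. So these asymptotics determine $\gamma_a$.

### 5.3. The blocks from $Z$

Let $y=\mathfrak s^\circ(\Phi_kF)$. We have
$$j^*\widehat\Gamma_Y=\widehat\Gamma_Z\,\Gamma(1-p)^\varepsilon\prod_i\Gamma(1+p+\delta_i).$$
Riemann–Roch for $j$ and the reflection formula give
$$\widehat\Gamma_Y\operatorname{Ch}\Phi_kF=(2\pi\mathrm i)^\varepsilon j_*\Big(\widehat\Gamma_Z\operatorname{Ch}F\ e^{-\mathrm i\nu\theta_kp}\,\frac{\prod_i\Gamma(1+p+\delta_i)}{\Gamma(1+p)^\varepsilon}\Big).$$

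Put $g_Z(t)=\Gamma(1+t)^{-\varepsilon}\prod_i\Gamma(t+\delta_i)$. For $m\ge1$ we have $g_Z(t-m)=(-1)^{\varepsilon m}(-t)^\varepsilon a_m(t)g_Z(t)$. Also $\xi^\nu=(-1)^\varepsilon q$. So (5.1) and (5.2) give
$$(\alpha,z^\mu y)=\frac{(2\pi\mathrm i)^\varepsilon}{(2\pi)^{\dim Y/2}}\int_Zz^{c_1(Z)+\rho}\,\widehat\Gamma_Z\operatorname{Ch}F\sum_{m\ge0}\operatorname{Res}_{t=-m}f_\alpha(t)g_Z(t)\xi^{-\nu t}.\tag{5.5}$$

Take $\arg z=\theta_k$, so that $\xi\to+\infty$. The sum of residues equals $\frac1{2\pi\mathrm i}\int_{\operatorname{Re}t=\xi}$ of the same function. Indeed, the integral over $\operatorname{Re}t=\frac12-m$ is $O(C^m/m!^\nu)$ as $m\to\infty$.

On $t=\xi(1+\mathrm iv)$, Stirling's formula gives, uniformly in $v\in\mathbb R$,
$$g_Z(t)\xi^{-\nu t}=(2\pi)^{\nu/2}t^{\rho-\varepsilon-\nu/2}e^{\nu\xi\phi(v)}(1+O(\xi^{-1})),\qquad\phi(v)=(1+\mathrm iv)(\log(1+\mathrm iv)-1).$$
Here $\phi(v)=-1-v^2/2+O(v^3)$ and $(\operatorname{Re}\phi)'=-\arctan v$. Laplace's method therefore gives
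$$\frac1{2\pi\mathrm i}\int t^lg_Z(t)\xi^{-\nu t}dt=\frac{(2\pi)^{(\nu-1)/2}}{\sqrt\nu}\,\xi^{\,l-\varepsilon+\rho+(1-\nu)/2}e^{-\nu\xi}\big(1+O(\xi^{-1/2})\big).\tag{5.6}$$

Thus $e^{u_k/z}y$ has moderate growth on this ray. The ray lies in $\Sigma_\theta$ if $|\theta-\theta_k|\le\pi/2$. On it, $\operatorname{Re}(u_k/z)>\operatorname{Re}(u_a/z)$ for every $a\ne k$. Hence $y_a=0$ for $a\ne k$.

Now take $\alpha=j_*\pi^*\beta$, so that $f_\alpha=(-t)^\varepsilon\beta$. Since $(z\xi)^\rho=e^{\mathrm i\theta_k\rho}$, formulas (5.5) and (5.6) give exactly (5.4) with $\gamma_k=\widehat\Gamma_Z\operatorname{Ch}F$. So $R_k^\theta=\Phi_k$.

### 5.4. The block from $X$

Let $\varepsilon=1$, and let $\iota:Z\hookrightarrow X$ be the inclusion. Put $g_X(t)=\Gamma(-t)\prod_i\Gamma(t+\delta_i)$. We first prove that
$$\varphi_*(q^{-p}\widehat\Gamma_Y)=\widehat\Gamma_X+\iota_*\big(\widehat\Gamma_Z\operatorname{Res}_{t=0}g_X(t)q^{-t}\big).\tag{5.7}$$

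For $h\in tH(Z)[[t]]$, put $\langle h\rangle=-j_*\big((h/t)(p)\big)$. This operation is multiplicative, and $\langle t\rangle=p$. Apply Riemann–Roch to the exact sequence [Fu, Lemma 15.4]
$$0\to T_Y\to\varphi^*T_X\to j_*(\pi^*V/\mathcal O(-1))\to0.$$
It gives
$$\operatorname{ch}T_Y-\varphi^*\operatorname{ch}T_X=\Big\langle e^{-t}-1+\sum_i(e^{t+\delta_i}-e^{\delta_i})\Big\rangle.$$
Since $\log\widehat\Gamma$ is linear in the components of the Chern character, it follows that
$$q^{-p}\widehat\Gamma_Y=\varphi^*\widehat\Gamma_X\,(1+\langle\Theta-1\rangle),\qquad\Theta=q^{-t}\Gamma(1-t)\prod_i\frac{\Gamma(1+t+\delta_i)}{\Gamma(1+\delta_i)}.$$
Now push forward. We have $\operatorname{Res}_{t=0}1/(tP)=0$ and $\iota^*\widehat\Gamma_X\cdot\Theta/(tP)=-\widehat\Gamma_Zg_Xq^{-t}$. This proves (5.7).

Let $y=\mathfrak s^\circ(\varphi^*F)$ and $\gamma=z^{c_1(X)}\operatorname{Ch}F$. For $m\ge1$ we have $g_X(t-m)=-t\,a_m(t)g_X(t)$. So (5.1) and (5.2) give
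$$\begin{aligned}(2\pi)^{\dim Y/2}(\alpha,z^\mu y)={}&\int_Y\alpha\,q^{-p}\widehat\Gamma_Y\varphi^*\gamma-\int_Z\gamma\,\widehat\Gamma_Z\operatorname{Res}_{t=0}f_\alpha g_Xq^{-t}\\&+\int_Z\gamma\,\widehat\Gamma_Z\sum_{m\ge0}\operatorname{Res}_{t=-m}f_\alpha g_Xq^{-t}.\end{aligned}$$

The first line is a polynomial in $\log z$. As before, the last sum equals $\frac1{2\pi\mathrm i}\int_{\operatorname{Re}t=1/2}f_\alpha g_Xq^{-t}dt$. This integral converges for $|\arg q|<(r+1)\pi/2$, that is, for $|\arg z|<\pi/2+\pi/\nu$. On closed subsectors it is $O(|z|^{\nu/2})$.

So if $|\theta|<\pi/\nu$, the section $y$ has moderate growth on both rays $\arg z=\theta\pm\pi/2$. Each $e^{-u_k/z}$ grows exponentially on one of them. Hence every $y_k$ vanishes.

For $\alpha$ pulled back from $X$, formula (5.7) shows that the first line equals $\int_X\alpha\,\widehat\Gamma_X\gamma$. Comparing with (5.3) gives $\gamma_*=\widehat\Gamma_X\operatorname{Ch}F$. So $R_*^\theta=\Phi_*$. This proves Theorem 3.2(3). ∎

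## 6. Mutations and Gamma conjecture II

### 6.1. Proof of Theorem 3.2(4)

This is the usual mutation argument, as in [GGI], applied to blocks. Fourier–Mukai functors act on $K^0_{\rm top}(\cdot)_{\mathbb C}$ compatibly with adjoints and mutations.

Let $z\to0$ along $\arg z=\theta+\pi/2$ in (3.1), which also holds for $\mathfrak s^\circ$. This gives
$$\chi(\operatorname{Im}R_b^\theta,\operatorname{Im}R_a^\theta)=0\qquad\text{for }a<_\theta b.\tag{6.1}$$
By uniqueness of sectorial lifts, $R^\theta_a$ is locally constant in admissible $\theta$.

**Crossing one wall.** Let $\bar\theta$ be a nonadmissible direction, and let $\theta',\theta''$ be nearby directions on its two sides. Say that $b$ is *ahead of* $a$ if $u_b\in u_a+e^{\mathrm i\bar\theta}\mathbb R_{>0}$.

At $s=0$, the flat automorphism $\Psi^{\theta'}(\Psi^{\theta''})^{-1}$ is asymptotic to $1$ on all rays with $|\arg z-\bar\theta|<\pi/2$. So its diagonal blocks are identities, and its block from $a$ to $b\neq a$ vanishes unless $b$ is ahead of $a$. Therefore
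$$R_a^{\theta''}F-R_a^{\theta'}F\in W_a:=\sum_{b\text{ ahead of }a}\operatorname{Im}R_b^{\theta'}=\sum_{b\text{ ahead of }a}\operatorname{Im}R_b^{\theta''}.\tag{6.2}$$

Let $I'\subset I$ contain every index that is ahead of one of its members. Suppose the $R_a^{\theta'}$, $a\in I'$, are induced by fully faithful functors whose images, in the order $<_{\theta'}$, form a semiorthogonal decomposition of a subcategory. We claim that the same holds for $\theta''$, with a mutation of this decomposition.

Indices whose $u_a$ lie on one line parallel to $e^{\mathrm i\bar\theta}$ are consecutive, and their order reverses at the wall. Mutate each block through the blocks ahead of it. This produces the new order. On $K$-theory it changes $R_a^{\theta'}F$ by an element of $W_a$, making it orthogonal to $W_a$ on the side prescribed by the new order.

These two properties determine the class. Indeed, $\chi|_{W_a}$ is block triangular with nondegenerate diagonal blocks. By (6.1) and (6.2), $R_a^{\theta''}F$ has both properties. This proves the claim.

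**Reaching a common direction.** Fix an admissible $\vartheta>0$ smaller than $\pi/\nu$, than every positive $\theta_k$, and than every $\pi+\theta_k$. Let $\theta$ decrease from $\pi$ to $\vartheta$, and follow the set $I_\theta=\{k\in I:\theta_k>\theta\}$.

For $k\in I_\theta$, every point of $u_k+e^{\mathrm i\theta}\mathbb R_{>0}$ is nonzero and has argument between $\theta$ and $\theta_k$. So the claim applies to $I_\theta$ at every wall.

When $\theta$ passes $\theta_k$, adjoin the block $k$. By part (3), $R_k^\theta=\Phi_k$ at that moment. This block is last in $I_\theta$ both for Orlov's order and for $<_\theta$.

By induction, the $R_k^\vartheta$ with $\theta_k>\vartheta$ come from a mutation of the corresponding part of Orlov's decomposition. The symmetric argument, with $\theta$ increasing to $\vartheta$, treats the $k$ with $\theta_k<\vartheta$. For a blowup, $R_*^\vartheta=\Phi_*$, and this block lies between the two groups in both orders.

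This proves (4) for $\vartheta$. Crossing walls with $I'=I$ proves it for every admissible $\theta$. ∎

### 6.2. Proof of Theorem C

We use the formulation of [GGI, Conjecture 4.6.1], without the Fano hypothesis. Say that $Y$ *satisfies Gamma conjecture II* if there exist:

- a point $\tau\in\Omega_Y$ where $E\star_\tau$ has simple spectrum $v_1,\dots,v_m$;
- a phase $\theta$ with $\operatorname{Im}(e^{-\mathrm i\theta}v_1)>\dots>\operatorname{Im}(e^{-\mathrm i\theta}v_m)$;
- a full exceptional collection $(F_1,\dots,F_m)$ such that, as $z\to0$ in $\Sigma_\theta$, each $e^{v_l/z}\mathfrak s_Y(F_l)$ tends to a $v_l$-eigenvector of square $1$.

These eigenvectors are the normalized idempotents. The points of $\Omega_Y$ with simple spectrum form a connected set. When $(\tau,\theta)$ varies, the asymptotic basis changes by mutations. So the property holds for all such pairs if it holds for one [GGI, Remark 4.6.3; GI, Remark 4.13]. This argument does not use the Fano condition.

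Suppose every $Y_a$ satisfies the conjecture. Fix an admissible $\theta$ and a small $x$ with nonzero coordinates. The map $\tau\mapsto(\sigma_a(x,\tau))$ is a local biholomorphism. So we can choose a small $\tau$ for which the Euler multiplication of every $Y_a$ has simple spectrum. That spectrum is close to $u_a$.

The isometry $\Psi|_{z=0}$ intertwines the Euler multiplications. Hence the spectrum for $Y$ is simple, and eigenvectors of square $1$ correspond. Perturb $\theta$ so that it orders this spectrum strictly. This does not change $\Psi^\theta$.

Let $(F_{a,l})_l$ be the full exceptional collection on $Y_a$ for these choices. By Theorem 3.2(4), the objects $R_a^\theta F_{a,l}$, ordered first by $<_\theta$ and then by $l$, form a full exceptional collection on $Y$. This is the required order, because the clusters of eigenvalues are small. By parts (1) and (2),
$$\mathfrak s_Y(R_a^\theta F_{a,l})=(\Psi^\theta)^{-1}\mathfrak s_{Y_a}(F_{a,l})$$
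has the required asymptotics. So $Y$ satisfies the conjecture.

A point satisfies the conjecture. Hence so does every member of the smallest class of varieties that contains a point and is closed under the two operations of Theorem C. This class is closed under products, since both operations commute with taking a product.

Rational surfaces are iterated point blowups of $\mathbb P^2$ or of Hirzebruch surfaces. Bott–Samelson varieties and complete flag varieties of types $A$ and $C$ are towers of projective bundles. Finally, by Keel [Ke], $\overline M_{0,n+1}$ is an iterated blowup of $\overline M_{0,n}\times\mathbb P^1$ along products of smaller spaces $\overline M_{0,m}$. So all these varieties lie in the class. ∎
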